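# Periodic homogenization can destroy the differentiability of a smooth uniformly elliptic operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** The effective operator of a periodic, fully nonlinear, uniformly elliptic equation is always Lipschitz. For concave equations it is known to be as smooth as the original operator. We show that without concavity even differentiability can be lost. In every sufficiently large dimension we construct a $C^\infty$ periodic uniformly elliptic operator whose effective operator has a corner. The same construction gives a smooth autonomous equation whose Dirichlet solution is not differentiable with respect to the boundary data. The proof realizes a linear operator with two competing families of subsolutions as the linearization of a smooth equation at a singular solution.

## 1. Introduction

Equations of the form $F(D^2u,x/\varepsilon)=0$ describe controlled diffusions and stochastic games in heterogeneous media. When $F$ is uniformly elliptic and $\varepsilon\to0$, their solutions converge to solutions of an effective equation $\bar F(D^2u)=0$. This was proved by Evans [7] for periodic media and by Caffarelli, Souganidis and Wang [5] for random media; see [3] for rates. The operator $\bar F$ inherits the ellipticity constants of $F$, so it is Lipschitz.

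Much of the finer theory requires more. Higher order expansions differentiate $\bar F$. Savin's small perturbation theorem [15] and the partial regularity theorem of Armstrong, Silvestre and Smart [2] need a $C^1$ operator, and Chu [6] has shown that the latter fails without such a hypothesis. One therefore wants to know whether smoothness of $F$ passes to $\bar F$.

Two positive results are closest to this question. Kim and Lee [9] raised it in the periodic setting and answered it for concave $F$, using the Evans–Krylov estimates for the corrector. Armstrong, Ferguson and Kuusi [1] proved the analogous statement for random, uniformly convex variational problems. For nonconcave $F$ the Evans–Krylov estimates fail, by the singular solutions of Nadirashvili and Vlăduţ [12, 13]; see [11, 18] for lower dimensions. Those examples say nothing about $\bar F$. To our knowledge, neither a general improvement of the Lipschitz bound nor a smooth $F$ with nonsmooth $\bar F$ was known. We settle the question at the level of the first derivative.

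**Theorem 1** (Informal version). *In sufficiently high dimension:*

1. *there is a smooth, periodic, uniformly elliptic $F$ for which $\bar F$ is not differentiable;*
2. *there is a smooth uniformly elliptic equation $G(D^2w)=0$ whose solution does not depend differentiably on its boundary data.*

The precise statements are Theorems 2 and 3.

The proof has two ingredients. The first is a linear operator, singular on a Cantor set, which can be regularized in two incompatible ways. This is a form of the nonuniqueness phenomenon discovered by Nadirashvili [10] and developed by Safonov [14]. We need a version with a prescribed radial drift, and build it by amplifying a bias at each scale, in the manner of von Neumann's majority circuits [17].

The second is a singular solution $u$ whose Hessian determines the point at which it is evaluated. The coefficients of the linear operator then become a smooth function of $D^2u$. Here we use the method of [12, 13], in which the equation is built from the set of Hessians of a cubic divided by a power of the norm. Our cubics are the Clifford cubics of [16], and position is recorded by dyadic frequencies folded into finitely many coordinates, as in Assouad's embedding [4]. Positive and negative perturbations of $u$ select different regularizations, and this produces the corner.

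Section 2 states the results. Sections 3 and 4 provide the two ingredients, Section 5 combines them, and Section 6 concludes. Three technical lemmas are proved in the appendices.

## 2. Basic assumptions and main results

Let $\mathbb S^d$ denote the symmetric $d\times d$ matrices, with $A:B=\operatorname{tr}AB$. Inequalities in $\mathbb R^2$ are componentwise. A function is *strictly convex in the direction $e$* at a point if its second derivative along $e$ is positive there.

### 2.1. Assumptions and statements

We call $F:\mathbb S^d\times\mathbb R^d\to\mathbb R$ *admissible* if it satisfies the following two conditions.

**Assumption 1** (Ellipticity). $\lambda I\le D_MF\le\Lambda I$ for some $0<\lambda\le\Lambda$.

**Assumption 2** (Smoothness). $F$ is $C^\infty$ and periodic in $x$, and every derivative of $D_MF$ in $(M,x)$ is bounded.

Admissible operators obey the comparison principle for viscosity solutions [8]. By [7], for each $M$ there is a unique constant $\bar F(M)$ such that $F(M+D^2w,x)=\bar F(M)$ has a periodic viscosity solution. Comparison also gives, for continuous periodic $w$,
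$$F(M+D^2w,x)\ge c\ \text{ in the viscosity sense}\quad\Longrightarrow\quad\bar F(M)\ge c.\tag{1}$$

**Theorem 2.** *There is $d_0$ with the following property. For every $d\ge d_0$ there are an admissible $\mathbb Z^d$-periodic operator and $c>0$ such that, with $N=e_d\otimes e_d$,*
$$\bar F(tN)+\bar F(-tN)-2\bar F(0)\ge ct\qquad\text{for all small }t>0.$$
*In particular $\bar F$ is not differentiable at $0$.*

**Theorem 3.** *Let $n=d_0-1$. There are an admissible $G$ independent of $x$, a bounded convex domain $\Omega\subset\mathbb R^n$, functions $g\in C(\partial\Omega)$ and $\varphi\in C^\infty(\mathbb R^n)$, a point $x_0\in\Omega$ and $c>0$ such that the viscosity solutions of $G(D^2w_t)=0$ in $\Omega$, $w_t=g+t\varphi$ on $\partial\Omega$, satisfy*
$$w_t(x_0)+w_{-t}(x_0)-2w_0(x_0)\ge ct\qquad\text{for all small }t>0.$$

### 2.2. Two elementary tools

For $\delta>0$ let $|\cdot|_\delta$ be smooth, even, convex, and equal to $|\cdot|$ outside $(-\delta,\delta)$. The regularized maximum is
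$$s\vee_\delta t=\tfrac12(s+t+|s-t|_\delta).$$
It lies between $\max(s,t)$ and $\max(s,t)+\delta/2$, and equals $\max(s,t)$ when $|s-t|\ge\delta$. It is convex, and its gradient is a probability vector. Hence
$$\mathcal L(f\vee_\delta g)\ge\min(\mathcal Lf,\mathcal Lg)\tag{2}$$
for every linear, possibly degenerate, elliptic operator $\mathcal L$ without zeroth order term.

**Lemma 1.** *Let $g\in C^\infty(\mathbb R^k)$ tend to $-\infty$ at infinity and be strictly convex in the radial direction for $|x|\ge R>0$. Given $R'>R$, there is a smooth periodic function, of period larger than $2R'$, which equals $g$ on $B_{R'}$ and has a direction of strict convexity at every point outside the translates of $B_R$.*

*Proof.* Choose $K_0$ and $R''>R'$ with $g>1-K_0$ on $B_{R'}$ and $g<-1-K_0$ outside $B_{R''}$. Let $s\ge0$ be smooth and periodic, equal to $t^2$ for $|t|\le R''+1$, with a nondegenerate maximum as its only other critical point in a period. Put $S=\sum_js(x_j)$.

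The Hessian of $e^{-KS}$ is a positive multiple of $K\nabla S\otimes\nabla S-D^2S$. For large $K$ it has a positive eigenvalue outside the translates of $B_R$, and it is positive in the radial direction for $R\le|x|\le R''+1$. Take $g\vee_{1/4}(\frac12e^{-KS}-K_0)$ on $B_{R''+1}$, and $\frac12e^{-KS}-K_0$ on the rest of the period cell. ∎

## 3. Competing subsolutions in the linear setting

Write $x=(y,z)\in\mathbb R^m\times\mathbb R^3$, $r=|y|$ and $\hat y=y/r$. On a torus, $r$ is the distance from $y$ to the period lattice. A *reduced operator* acts on functions of $(r,z)$ by
$$\alpha\,\Delta_*+A:D_z^2,\qquad \Delta_*=\partial_r^2+\frac{2}{3r}\partial_r .$$
We require the scalar $\alpha(r,z)$ and the matrix $A(r,z)$ to be smooth for $r>0$, uniformly positive, and to satisfy $|D^k(\alpha,A)|\le C_kr^{-k}$ for all $k\ge0$. The drift $2/(3r)$ is needed in Section 4.

**Theorem 4.** *Let $m\ge2$. There exist:*

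- *a torus $\mathbb T=(\mathbb R/\ell_1\mathbb Z)^m\times(\mathbb R/\ell_2\mathbb Z)^3$ with $\ell_1>4$, and $f\in C^\infty(\mathbb T)$;*
- *reduced operators $\mathcal L_0,\dots,\mathcal L_J$ on $\{r\le1\}\subset\mathbb T$;*
- *a smooth positive definite matrix field $a_{\rm out}$ on $\mathbb T$;*
- *a cutoff $\zeta(r)$ equal to $1$ for $r\le\frac14$ and to $0$ for $r\ge\frac12$;*

*and constants $c,C>0$ with the following property. Put $\mathcal L=\zeta\mathcal L_0+(1-\zeta)a_{\rm out}:D^2$, $f_1=f$ and $f_2=-f$. For every large $K$ there are $v_1,v_2\in C^\infty(\mathbb T)$, depending only on $(r,z)$ for $r\le1$, and weights $1\le\omega_i\le CK$ with $|D^2v_i|\le C\omega_i$, such that for each $i$, at each point with $r>0$, either*
$$\mathcal Lv_i\ge f_i+c\,\omega_i\tag{3}$$
*or*
$$r\le\tfrac14,\qquad\omega_i\ge K,\qquad\max_{1\le j\le J}\mathcal L_jv_i\ge c\,\omega_i.\tag{4}$$
*Moreover, there is a closed bounded cylinder $\mathcal C\subset\{r\le\frac14\}$ on which this alternative also holds with $f_i$ replaced by $0$. The values of $v_i$ on $\partial\mathcal C$ do not depend on $K$, and at a fixed interior point $x_0$,*
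$$(v_1+v_2)(x_0)\ge c+\max_{\partial\mathcal C}(v_1+v_2).\tag{5}$$

### 3.1. The basic cell

We iterate the following object, which is constructed in Appendix A.

**Lemma 2.** *There are a smooth $V=(V_1,V_2):\mathbb R^3\to\mathbb R^2$, numbers $R>3$ and $\rho>0$, disjoint closed balls $\bar B(o_j,R\rho)\subset B_1$, vectors $k_j\in\mathbb R^2$, and diagonal matrices $\theta_j$ with diagonal entries in $(\rho^{1/4},\frac12]$, for $j=0,1,2$, such that:*

- *(a) for $|z|\ge2$ both $V_i$ are strictly convex in the direction $z$, and $V_1+V_2\to-\infty$ at infinity;*
- *(b) for $2\rho\le|z-o_j|\le R\rho$ both are strictly convex in the direction $z-o_j$;*
- *(c) at every point outside the balls $B(o_j,2\rho)$ they have a common direction of strict convexity;*
- *(d) each $V_i$ separately has such a direction at every point;*
- *(e) the function $V^j(z)=k_j+\theta_jV((z-o_j)/\rho)$ satisfies $V^j>V$ on $\bar B(o_j,3\rho)$ and $V^j<V$ on $\partial B(o_j,R\rho)$.*

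### 3.2. Proof of Theorem 4

*Step 1: iteration.* Let $\psi(r)=\lambda_0(1+25r^2)^{1/8}$, with $\lambda_0>0$ small. Direct computation gives $\Delta_*\psi<0$ and $\psi''<0$ for $r\ge1$. If $\theta$ is a diagonal entry of some $\theta_j$, then $\theta>\rho^{1/4}$, and so
$$b(r):=\theta\psi(r/\rho)-\psi(r)\to+\infty,\qquad b\ge-C\lambda_0,\qquad |b|\le C\lambda_0\ \text{ on }[0,2].$$
Set $\phi_j(r,z)=(\rho r,o_j+\rho z)$ and
$$\mathcal C=\{r\le2/\rho,\ |z|\le3\},\qquad\mathcal C'=\{r<1/\rho,\ |z|<2\},\qquad\mathcal D=\mathcal C\setminus\textstyle\bigcup_j\phi_j\mathcal C'.$$

A *tree* $\mathcal T$ is either a leaf or a triple $(\mathcal T_0,\mathcal T_1,\mathcal T_2)$ of finite trees. For a leaf put $U^{\mathcal T}=U^0:=V(z)-\psi(r)(1,1)$. Otherwise put, componentwise,
$$U^{\mathcal T}=U^0\vee_\delta\big(k_j+\theta_jU^{\mathcal T_j}\circ\phi_j^{-1}\big)\qquad\text{for }|z-o_j|\le R\rho,$$
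and $U^{\mathcal T}=U^0$ elsewhere.

Fix $\lambda_0$ and $\delta$ small compared with the gaps in (e). By induction on the tree, $U^{\mathcal T}$ is a smooth function of $(r^2,z)$ and
$$U^{\mathcal T}\circ\phi_j=k_j+\theta_jU^{\mathcal T_j}\ \text{ on }\mathcal C,\qquad 0\le U^{\mathcal T}-U^0\le C.\tag{6}$$
The second bound is uniform in $\mathcal T$ because $\theta_j\le\frac12$. Since $b\to\infty$, there is an $R_1$, independent of $\mathcal T$, such that $U^{\mathcal T}=U^0$ whenever $|z|\ge1$ or $r\ge R_1$.

It follows that outside $\bigcup_j\phi_j\mathcal C'$ the function $U^{\mathcal T}$ depends only on a bounded number of generations of $\mathcal T$. Indeed, if $r<1$ then $|z-o_j|\ge2\rho$, so the children contribute only copies of $U^0$. If $r\ge1$, the descendants of generation $k$ do not contribute once $\rho^{-k}\ge R_1$. Thus only finitely many different functions occur on $\mathcal D$.

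*Step 2: the operators.* For $r\ge1$ we have $\Delta_*U^{\mathcal T}>0$, by (2) and induction. At a point of $\mathcal D$ with $r<1$, properties (a)–(c) and (2) give one $z$-direction in which both components of every $U^{\mathcal T}$ are strictly convex. Add small multiples of $\Delta_*+\Delta_z$ to these degenerate operators and use a partition of unity. This gives an operator $\mathcal L^\emptyset$ of reduced form, with coefficients smooth up to $r=0$, such that $\mathcal L^\emptyset U_i^{\mathcal T}\ge c$ near $\mathcal D$ for all $i$ and $\mathcal T$.

For a word $\nu$ in $\{0,1,2\}$ let $\phi_\nu$ and $\theta_\nu$ be the corresponding compositions. Let $\mathcal L^\nu$ have the coefficients of $\mathcal L^\emptyset$ composed with $\phi_\nu^{-1}$. Take a cutoff $\chi$ equal to $1$ on $\mathcal C'$ and supported in $\mathcal C$, and define on $\mathcal C$
$$\mathcal L_0=\sum_\nu\Big(\chi\circ\phi_\nu^{-1}-\sum_j\chi\circ\phi_{\nu j}^{-1}\Big)\mathcal L^\nu .$$
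For the empty word, the first $\chi$ is replaced by $1$. The $\nu$-th term is supported in $\phi_\nu\mathcal D$, where $r\le C\rho^{|\nu|}$. Hence $\mathcal L_0$ is a reduced operator.

By (d) and compactness, there are also reduced operators $\mathcal L_1,\dots,\mathcal L_J$ with constant coefficients such that $\max_j\mathcal L_jU_i^0\ge c$ on $\mathcal C$ for $i=1,2$.

*Step 3: stopping.* Put $\omega_{\nu,i}=\rho^{-2|\nu|}(\theta_\nu)_{ii}$. From a node to a child this number grows by a factor in $[2,C]$. Let $\mathcal T^i$ be the tree in which a branch stops as soon as $\omega_{\nu,i}\ge K$. Define $\omega_i(x)=\omega_{\nu,i}$, where $\nu$ is the deepest node of $\mathcal T^i$ with $x\in\phi_\nu\mathcal C$. Set $\omega_i=1$ outside $\mathcal C$.

By (6) and Step 2, the function $U_i^{\mathcal T^i}$ has Hessian at most $C\omega_i$ on $\mathcal C$. It satisfies $\max_{j\ge1}\mathcal L_jU_i^{\mathcal T^i}\ge c\omega_i$ in the cylinders of the leaves, and $\mathcal L_0U_i^{\mathcal T^i}\ge c\omega_i$ in the rest of $\mathcal C$. For large $K$ it is independent of $K$ outside $\mathcal C_0=\bigcup_j\phi_j\mathcal C$.

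*Step 4: periodic extension.* By Lemma 1, extend $V_1+V_2$ from $B_4$ to a periodic function $h$ with a direction of strict convexity outside the translates of $B_2$. Write $h=\tilde V_1+\tilde V_2$, with $\tilde V_i$ smooth, periodic and equal to $V_i$ on $B_4$. Let $r_1=R_1+2/\rho$. By Lemma 1 again, extend $-\psi(|y|)$ from $B_{8r_1}$ to a periodic $\Psi(y)$ with a direction of strict convexity for $r\ge1$. Define
$$v_i=\tilde V_i(z)+\Psi(y)+\big(U_i^{\mathcal T^i}-U_i^0\big).$$

Outside $\mathcal C'$ and for $r\le4r_1$, the sum $v_1+v_2$ satisfies $\Delta_*(v_1+v_2)>0$ if $r\ge1$, and has a $z$-direction of strict convexity if $r<1$. So $\mathcal L_0$ extends to $\{r\le4r_1\}$ with $\mathcal L_0(v_1+v_2)\ge c$ outside $\mathcal C$. For $r\ge r_1$ the sum equals $h+2\Psi$, and we choose $a_{\rm out}$ so that $a_{\rm out}:D^2(v_1+v_2)\ge c$ there. Finally, dilate all variables so that $4r_1$ becomes $1$, and choose $\zeta$.

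Let $\chi_1$ be a smooth function of $(r^2,z)$ with values in $[0,1]$, equal to $0$ on $\mathcal C_0$ and to $1$ outside $\mathcal C$. The function $f^*=\frac12\chi_1\mathcal L(v_1-v_2)$ is continuous and independent of $K$. Outside $\mathcal C_0$,
$$\mathcal Lv_1-f^*=(1-\chi_1)\mathcal Lv_1+\tfrac12\chi_1\mathcal L(v_1+v_2)\ge c/2,$$
and the same bound holds for $\mathcal Lv_2+f^*$. A smooth uniform approximation $f$ of $f^*$ now gives the alternative (3)–(4).

For small $c'>0$ we have $\mathcal L_0(v_1+v_2+c'\chi_1)>0$ in $\mathcal C\setminus\mathcal C_0$, including at $r=0$. The maximum of this function over the closure of that region is therefore attained on the boundary. It is not attained on $\partial\mathcal C$ unless the sum $v_1+v_2$ is at least as large on $\partial\mathcal C_0$. To see this last point, note that $\mathcal L(v_1+v_2+c'\chi_1)>0$ on all of $\mathbb T\setminus\mathcal C_0$, so the maximum over the closure of $\mathbb T\setminus\mathcal C_0$ is attained at some $x_0\in\partial\mathcal C_0$. Since $\chi_1(x_0)=0$ and $\chi_1=1$ on $\partial\mathcal C$, this gives (5). The point $x_0$ can be chosen independently of $K$. ∎

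## 4. Incorporating the nonlinearity: a singular solution

We now show that any reduced operator can be realized by linearizing a smooth equation.

### 4.1. A cubic form

Let $E_1,\dots,E_q$ be real symmetric matrices of size $2^q$ with $E_iE_j+E_jE_i=2\delta_{ij}I$. One may take
$$E_j=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)^{\otimes(j-1)}\otimes\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)\otimes I.$$
Write $E_b=\sum b_iE_i$ and
$$P(\sigma,b)=\tfrac12\langle E_b\sigma,\sigma\rangle,\qquad(\sigma,b)\in\mathbb R^{2^q}\times\mathbb R^q.$$
For $Z\ne0$ and $\hat Z=Z/|Z|$ put
$$\mathbf n_\lambda(Z)=\nabla P(\hat Z)-\lambda P(\hat Z)\hat Z.$$
Thus $\mathbf n_2$ is the gradient of $W(Z)=P(Z)/|Z|^2$. The next lemma is proved in Appendix B.

**Lemma 3.** *There is $c_0>0$, independent of $q$, with the following property. For every vector $e$ and every diagonal matrix $0\le\Theta\le I$, there is a subspace of dimension at least $q-1$ whose unit vectors $\xi$ satisfy*
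$$D^2P(e)[\xi,\xi]\ge\Theta e\cdot\mathbf n_\lambda(Z)+c_0|e|\qquad\text{for all }Z\ne0,\ \lambda\in\{2,5\}.$$
*Also $|\nabla P|\le1$ and $|\mathbf n_\lambda|\le1$ on the unit sphere.*

### 4.2. The solution and its Hessian

We choose parameters in this order: $\kappa$ small, integers $L$ and $p$ large, $\eta$ small, and $T\ge1$. Below, $O(\cdot)$ and $\asymp$ involve absolute constants. The constants $C'$ may depend on $\kappa,L,p$, but not on $\eta$ or $T$.

Set $q=6p+4$ and $m=2^q+4$. Separating the last $6p$ coordinates of $b$, write the domain of $P$ as $\mathbb R^m\oplus(\mathbb C^p)^3$. Then
$$P(y+w)=P(y)+w\cdot Q(y),\qquad y\in\mathbb R^m,\ w\in(\mathbb C^p)^3,$$
where $Q$ is quadratic and $|Q(y)|\le r^2/2$.

Let $\gamma(t)=(1+t^2)^{-(1+\kappa)/2}$ and $\mu_j=2^{j\kappa}\gamma(2^jr)$. Let $\chi$ now be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $0<r\le1$ define
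$$g(r,s)=\sum_{j\ge0}\mu_j\,\chi(2^{j-L}r)\,e^{i2^js/T}\,\mathbf e_{j\bmod p}\in\mathbb C^p,\qquad\Gamma(r,z)=\eta\big(g(r,z_k)\big)_{k=1}^3,$$
$$u(y,z)=r^{-1-\kappa}P(y)+\Gamma(r,z)\cdot Q(y).\tag{7}$$
We regard $z$ modulo $2\pi T$, and write $X=D^2u$.

Let $j_0$ be defined by $1\le2^{j_0}r<2$. Only the indices $j\le j_0+L$ contribute to $g$, and the cutoff equals $1$ for $j<j_0+L$. Moreover
$$\mu_j\asymp2^{j\kappa}\quad(j\le j_0),\qquad\mu_j\asymp2^{j_0(1+\kappa)-j}\quad(j\ge j_0).\tag{8}$$
Consequently
$$|\Gamma|\le C'\eta r^{-\kappa},\qquad|D^kX|\le C'_kr^{-k-\kappa}.\tag{9}$$

Frequencies that share a coordinate of $\mathbb C^p$ could cancel. The following lemma, proved in Appendix C, excludes this.

**Lemma 4.** *Given $\kappa\in(0,\frac12)$, there are $L\ge\kappa^{-2}$ and $p>L$ with the following property. For any $r,s,s'$ put*
$$c_j=\mu_j\,|e^{i2^js/T}-e^{i2^js'/T}|,\qquad0\le j\le j_0+L.$$
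*Then there is a set $S$ of indices less than $j_0+L$, pairwise incongruent modulo $p$, such that*
$$\sum_{j\notin S}c_j\le\kappa\Big(\sum_{j\in S}c_j^2\Big)^{1/2}.$$

Write $g^\sharp=-r\partial_rg/(1+\kappa)$, and define $\Gamma^\sharp$ likewise. For $j\in S$ this operation multiplies the $j$-th term by $t^2/(1+t^2)\in[0,1]$, where $t=2^jr$. Let $D=g(r,s)-g(r,s')$ and $D^\sharp=g^\sharp(r,s)-g^\sharp(r,s')$. Lemma 4 gives
$$\max_jc_j\le2|D|,\qquad\sum_jc_j\le C'|D|,\qquad D^\sharp=\Theta D+O(\kappa|D|)\tag{10}$$
for some diagonal $0\le\Theta\le I$.

Put $Z=r^{-1-\kappa}y$. For two points $x,x'$, and for a direction $\dot x=(\dot y,\dot z)$, define the orthogonal sums
$$e=(Z-Z')+\big(\Gamma(r,z)-\Gamma(r,z')\big),\qquad\dot e=\dot Z+D_z\Gamma\,\dot z.$$
Dots denote derivatives along $\dot x$, and $y^\perp$ is taken in $\mathbb R^m$.

**Lemma 5.** *One can fix $\kappa,L,p,\eta$ so that, for every $T\ge1$ and all $0<r,r'\le1$:*

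- *(i) $|X(x)-X(x')|\le C'|e|$, and $X(x)-X(x')$ has an eigenvalue at least $c_0|e|/2$;*
- *(ii) $|e|\ge c_T\min(1,r^{-1-\kappa}|x-x'|)$ for some $c_T>0$;*
- *(iii) with $\lambda_+$ the largest eigenvalue of $\dot X|_{y^\perp}$,*
$$\lambda_+\ge\tfrac{c_0}2|\dot e|,\qquad\tfrac23\lambda_++\dot X[\hat y,\hat y]\ge\tfrac{c_0}2|\dot e|,\qquad|\dot X_{zz}|\le C'T^{-2}|\dot e|.$$

*Proof.* (i) The singular values of the differential of $y\mapsto Z$ are $r^{-1-\kappa}$ and $\kappa r^{-1-\kappa}$. By (9), at fixed $z$ the matrix $X$ is therefore a $C'$-Lipschitz function of $Z\in\{|Z|\ge1\}$. In the same way $\Gamma$ and $\Gamma^\sharp\cdot Q(\hat y)$ are $C'\eta$-Lipschitz. At fixed $y$, changing one coordinate of $z$ changes $X$ by at most $C'\eta\sum c_j$. With (10), this proves the upper bound.

For a unit vector $\xi\in y^\perp$, differentiating (7) gives
$$X[\xi,\xi]=D^2P(Z+\Gamma)[\xi,\xi]-(1+\kappa)\big(W(Z)+\Gamma^\sharp\cdot\mathbf n_2(Z)\big).$$
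Here we used $\Gamma^\sharp\cdot\mathbf n_2(Z)=\Gamma^\sharp\cdot Q(\hat y)$. Subtract the same identity at $x'$, with $\xi$ orthogonal to both $y$ and $y'$. With $Z_t=tZ+(1-t)Z'$,
$$W(Z)-W(Z')=\int_0^1\mathbf n_2(Z_t)\cdot(Z-Z')\,dt.$$

Replacing $y'$ by $y$ in the terms that contain $\Gamma$ or $\Gamma^\sharp$ costs $C'\eta|Z-Z'|$. Replacing $\mathbf n_2(Z)$ by $\mathbf n_2(Z_t)$ in the $\Gamma^\sharp$ term costs the same, because $|\Gamma^\sharp|\le C'\eta|Z|$ and $|\hat Z_t-\hat Z|\le2|Z-Z'|/|Z|$. Choose $\eta$ with $C'\eta\le\kappa$. Then (10) yields
$$(X(x)-X(x'))[\xi,\xi]=D^2P(e)[\xi,\xi]-\int_0^1\Theta e\cdot\mathbf n_2(Z_t)\,dt+O(\kappa|e|).\tag{11}$$
Here $0\le\Theta\le I$ is diagonal and equals the identity on $\mathbb R^m$.

The conditions $\xi\in\mathbb R^m$ and $\xi\perp y,y'$ have codimension at most $6p+2=q-2$. So $\xi$ can be taken in the subspace of Lemma 3. This proves (i) once $\kappa$ is a small multiple of $c_0$.

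(ii) On the ball $|Z'-Z|\le\frac12$, the inverse of $y\mapsto Z$ has derivative at most $C'r^{1+\kappa}$. This handles the $y$ variable. For one coordinate of $z$, let $h\in[0,\pi]$ be the distance between $s/T$ and $s'/T$ modulo $2\pi$. If $h\le2^{-j_0}$, then $c_{j_0}\asymp r^{-1-\kappa}h$. Otherwise $2^jh\in[1,\pi]$ for some $0\le j\le j_0$, and then $c_j$ is bounded below. Now use the first inequality in (10).

(iii) Let $x'\to x$ along $\dot x$ in (11), passing to a subsequence so that $\Theta$ converges. For unit $\xi\in\mathbb R^m$ orthogonal to $y$ and $\dot y$,
$$\dot X[\xi,\xi]=D^2P(\dot e)[\xi,\xi]-\Theta\dot e\cdot\mathbf n_2(Z)+O(\kappa|\dot e|).\tag{12}$$
Lemma 3 gives the first inequality. For the second, we claim that
$$\dot X[\hat y,\hat y]=2P(\hat Z)\,\hat Z\cdot\dot e+O(\kappa|\dot e|).\tag{13}$$

Write $\dot y=\dot r\hat y+\dot y_\perp$, so that $\dot Z=r^{-1-\kappa}(\dot y_\perp-\kappa\dot r\hat y)$. The derivative along $\dot y$ of the first term of (7) is homogeneous of degree $1-\kappa$. Its second radial derivative is therefore
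$$-\kappa(1-\kappa)r^{-1-\kappa}\big((2-\kappa)P(\hat y)\dot r+\nabla P(\hat y)\cdot\dot y_\perp\big)=2P(\hat Z)\,\hat Z\cdot\dot Z+O(\kappa|\dot Z|).$$
The derivative along $\dot y$ of the second term contributes at most $C'\eta|\dot Z|$.

The derivative along $\dot z$ contributes $\partial_r^2(r^2D_z\Gamma\,\dot z)\cdot Q(\hat y)$. Put $A_0=2^{j_0(1+\kappa)}/T$. By (8), the $L$ terms of $\partial_sg$ with $j_0\le j<j_0+L$ have size $\asymp A_0$, and they occupy distinct coordinates. The other terms sum to $O(A_0)$. Hence $|\partial_sg|\asymp\sqrt L\,A_0$ for large $L$. On the other hand,
$$(t^2\gamma)''=O\big((\kappa+(1+t)^{-2})\gamma\big),$$
so $|\partial_r^2(r^2\partial_sg)|=O((1+\kappa\sqrt L)A_0)$. Since $L\ge\kappa^{-2}$, this proves (13).

We have $\mathbf n_5=\mathbf n_2-3P(\hat Z)\hat Z$ and $\Theta\hat Z=\hat Z$. So (12) and (13) combine to
$$\tfrac23\dot X[\xi,\xi]+\dot X[\hat y,\hat y]=\tfrac23\big(D^2P(\dot e)[\xi,\xi]-\Theta\dot e\cdot\mathbf n_5(Z)\big)+O(\kappa|\dot e|).$$
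Lemma 3 gives the second inequality. The third holds because each $z$-derivative multiplies the $j$-th term of $g$ by $2^j/T\le C'/(rT)$. ∎

The dimension $m$ is now fixed, and it is an absolute constant. We also take $\eta$ so small that, for some $c>0$ and some unit vectors $y_\pm$,
$$\pm u(ry_\pm,z)\ge c\,r^{2-\kappa},\qquad|u|\le Cr^{2-\kappa}.\tag{14}$$
Put $u(0,z)=0$. By (14), no $C^2$ function touches $u$ from above or from below at a point with $y=0$.

### 4.3. Prescribing the linearization

**Theorem 5.** *Let $\mathcal L'=\alpha\Delta_*+A:D_z^2$ be a reduced operator of period $\ell_2$ in $z$. If $T$ is large and $2\pi T\in\ell_2\mathbb Z$, there is an admissible $G':\mathbb S^{m+3}\to\mathbb R$ such that, for $0<r\le\frac12$,*
$$G'(D^2u)=0,\qquad DG'(D^2u):D^2v=\mathcal L'v\quad\text{for every }v=v(r,z).$$

*Proof. Step 1: a matrix field normal to the Hessian set.* For $0<r<1$ put $H(\dot x)=r^{1+\kappa}\dot X$ and
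$$\mathcal J(\dot x)=\tfrac23\log\operatorname{tr}\exp\big(H(\dot x)|_{y^\perp}\big)+H(\dot x)[\hat y,\hat y]+\alpha^{-1}A:H(\dot x)_{zz}.$$
For large $T$, Lemma 5(ii) and (iii) give $\mathcal J(\dot x)\ge c|\dot x|$, uniformly in $x$.

Applied to $\pm\dot x$, they also show that the traceless part of $H(\dot x)|_{y^\perp}$ has norm at least $c|\dot x|$. Hence $\mathcal J$ is uniformly convex on bounded sets. It has a unique minimizer $\dot x_*$, which is bounded uniformly in $x$.

Let $B$ be $\exp(H(\dot x_*)|_{y^\perp})$ divided by its trace, and set
$$a=\alpha\big(\hat y\otimes\hat y+\tfrac23B\big)\oplus A.$$
This field is uniformly elliptic. The equation $\nabla\mathcal J(\dot x_*)=0$ says that $a:\dot X=0$ for every $\dot x$. The implicit function theorem and (9) give $|D^ka|\le C_kr^{-k}$. Since $\operatorname{tr}B=1$, we have $a:D^2v=\mathcal L'v$ for $v=v(r,z)$.

*Step 2: the operator near the Hessian set.* Let $\mathcal K=X(\{0<r\le\frac12\})$. Around a point $\bar x$ at radius $\bar r$, use the coordinates $x=\bar x+\bar r^{1+\kappa}\xi$. In these coordinates all derivatives of $X$ and $a$ of positive order are bounded, uniformly in $\bar x$. By Lemma 5,
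$$|X(x)-X(x')|\ge c\min(1,r^{-1-\kappa}|x-x'|).$$
So $X$ is an embedding, and $\mathcal K$ has a tubular neighbourhood of uniform radius.

On that neighbourhood, let $X(x(M))$ be the point of $X(\{0<r<1\})$ nearest to $M$. Put
$$\Phi(M)=a(x(M)):\big(M-X(x(M))\big).$$
All derivatives of $\Phi$ of positive order are bounded. On $\mathcal K$ we have $\Phi=0$ and, by Step 1, $D\Phi=a$. Hence $\Phi$ is uniformly elliptic in the $2\tau_1$-neighbourhood of $\mathcal K$, for some $\tau_1>0$.

*Step 3: extension.* Let $\mathcal P(M)=\max\{A':M\mid\lambda I\le A'\le\Lambda I\}$. Choose $\lambda,\Lambda$ so that this range contains $D\Phi$ on the $2\tau_1$-neighbourhood. By Lemma 5(i), we can also arrange that $\mathcal P(X-X')\ge|X-X'|$ for all $X,X'\in\mathcal K$.

Let $\mathcal N$ be the $\tau_2$-neighbourhood of $\mathcal K$, with $\tau_2\ll\tau_1$. Then
$$\Phi(M)-\Phi(M')\le\mathcal P(M-M')\qquad(M,M'\in\mathcal N).$$
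If $|M-M'|\le\tau_1$, this follows by integrating along the segment. Otherwise the right side is at least $\tau_1-C\tau_2$, while the left side is at most $C\tau_2$.

Consequently
$$\tilde\Phi(M)=\inf_{M'\in\mathcal N}\{\Phi(M')+\mathcal P(M-M')\}$$
extends $\Phi|_{\mathcal N}$ and satisfies $\lambda I\le D\tilde\Phi\le\Lambda I$ almost everywhere. Let $\tilde\Phi_\delta$ be its mollification at scale $\delta$. Let $\chi_2$ be a cutoff with bounded derivatives, equal to $1$ near $\mathcal K$ and supported in $\mathcal N$. Then
$$G'=\chi_2\Phi+(1-\chi_2)\tilde\Phi_\delta$$
is admissible for small $\delta$, because $|\nabla\chi_2|\,|\Phi-\tilde\Phi_\delta|\le C\delta$. ∎

**Remark.** The unboundedness of $D^2u$ is what makes Step 2 work. A displacement of size $r^{1+\kappa}$ moves the Hessian by a unit amount. Coefficients that oscillate on the scale $r$ therefore become functions of the Hessian with bounded derivatives.

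## 5. Incorporating the parameter: proof of Theorems 2 and 3

Apply Theorem 4 with the dimension $m$ of Section 4, and put $d_0=m+4$. Apply Theorem 5 to $\mathcal L_0,\dots,\mathcal L_J$, with one common $T$. This gives operators $G_0,\dots,G_J$.

Cut off $u$ between $r=\frac34$ and $r=1$, and extend it periodically in $y$. By Taylor's formula, for $0<r\le\frac12$ and $v=v(r,z)$,
$$G_j(D^2u+tD^2v)\ge t\mathcal L_jv-Ct^2|D^2v|^2.\tag{15}$$

Let $c$ be the constant of Theorem 4, and let $\tau>0$ be small. Put $\delta=c\tau/(4J+4)$ and
$$G=G_0\vee_\delta\big((G_1\vee_\delta\cdots\vee_\delta G_J)-c\tau/4\big).$$
This operator is admissible. It vanishes on $\mathcal K$, and it satisfies $G\ge G_0$ and $G\ge G_j-c\tau/4$ for every $j$. Define
$$F_0(M,x)=\zeta G(M)+(1-\zeta)\,a_{\rm out}:(M-D^2u).$$
Since $\zeta=1$ near $y=0$, the operator $F_0$ is admissible. The equation $F_0(D^2u,x)=0$ holds classically for $y\ne0$. By (14), it holds everywhere in the viscosity sense.

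For small $t>0$ take $v_1,v_2$ from Theorem 4 with $K=\tau/t$. Then $t\omega_i\le C\tau$, so the error term in (15) is at most $C\tau\,t\omega_i$. The constant here does not depend on $\tau$. Fix $\tau$ so that $C\tau\le c/2$.

Where (3) holds, we use $G\ge G_0$ to get
$$F_0(D^2u+tD^2v_i,x)\ge t(f_i+c/2).\tag{16}$$
Where (4) holds, we have $\zeta=1$ and $t\omega_i\ge\tau$. Using $G\ge G_j-c\tau/4$ for the maximizing $j$ gives
$$F_0(D^2u+tD^2v_i,x)\ge\tfrac c2t\omega_i-\tfrac{c\tau}4\ge\tfrac{c\tau}4.$$
For small $t$ this again implies (16). Since $v_i$ is smooth, (14) shows that (16) also holds across $\{y=0\}$ in the viscosity sense.

*Proof of Theorem 2.* For $d\ge d_0$ write points of $\mathbb R^d$ as $(x,x'')$, with $x\in\mathbb R^{m+3}$. Let $M',M''$ be the corresponding diagonal blocks of $M$. With $\beta=1+\max|f|$, set
$$F(M,(x,x''))=F_0(M',x)+(\beta-f(x))\operatorname{tr}M''.$$
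This operator is admissible. The function $u$ solves the cell problem for $M=0$, so $\bar F(0)=0$.

Apply (1) to $u+tv_1$ with $M=tN$, and to $u+tv_2$ with $M=-tN$. By (16),
$$\bar F(tN)\ge\beta t+ct/2,\qquad\bar F(-tN)\ge-\beta t+ct/2.$$
Adding these proves the inequality. A diagonal change of the variables $x$ turns the period lattice into $\mathbb Z^d$ and leaves $N$ unchanged. ∎

*Proof of Theorem 3.* Let $\Omega$ be the interior of $\mathcal C$. Take $g=u$, and take $\varphi=v_1$ for one fixed $K$. Then $w_0=u$.

On $\mathcal C$, the proof of (16) with $f_i=0$ shows that $u+tv_1$ and $u+tv_2$ are subsolutions of $G=0$. Comparison gives
$$w_t\ge u+tv_1,\qquad w_{-t}\ge u+t\Big(v_2-\max_{\partial\Omega}(v_1+v_2)\Big).$$
Add these inequalities at $x_0$ and use (5). ∎

## 6. Conclusion

Smoothness and uniform ellipticity of a periodic operator do not imply that its effective operator is differentiable. Thus the theorem of Kim and Lee [9] does not extend to general operators, even at first order. The same holds for stationary ergodic media, which include randomly shifted periodic ones.

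The dimension $d_0$ produced here is very large, and we have not tried to reduce it. We do not know the smallest dimension in which a corner can occur, or whether $F$ can be taken real analytic.

## Appendix A. Proof of Lemma 2

Let $O=\{\|z\|_1\le1\}\subset\mathbb R^3$ and $Y_i(z)=110|z_i|-100\|z\|_1$ for $i=1,2$. Let $\varepsilon$ be small. In this appendix, "absolute" means independent of $\varepsilon$.

*Step 1: a graph.* We prescribe a map $v$ with values in $\mathbb R^2$. It equals $Y$ on $\partial O$ and outside $O$, and it is affine on each segment listed below. Put
$$o_0=0,\qquad o_1=-o_2=\varepsilon(1,1,0),$$
$$t_j=o_j+\varepsilon e_3\quad(j=0,1,2),\qquad t_3=\varepsilon(0,2,-1),\qquad t_4=\varepsilon(2,0,-2).$$
From each centre $o_j$ draw four horizontal arms, ending at $o_j\pm\frac\varepsilon2e_1$ and $o_j\pm\frac\varepsilon2e_2$. Their values, and a target point for each endpoint, are as follows.

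| $j$ | $v(o_j)$ | $v(o_j\pm\frac\varepsilon2e_1)$, target | $v(o_j\pm\frac\varepsilon2e_2)$, target |
|---|---|---|---|
| 0 | $(4,4)$ | $(7,-9)$, $t_1$ | $(-9,7)$, $t_2$ |
| 1 | $(8,-8)$ | $(9,-101)$, $t_3$ | $(3,3)$, $t_0$ |
| 2 | $(-8,8)$ | $(3,3)$, $t_0$ | $(-101,9)$, $t_4$ |

Also draw:

- two vertical arms from each $o_j$ to $\partial O$, in the directions $\pm e_3$;
- four segments joining the corners $\pm e_1,\pm e_2$ of $O$ to $t_0$;
- the chord of $O$ through $t_3$ parallel to $e_1$, and the chord through $t_4$ parallel to $e_2$.

These segments meet only at the centres and at $t_0$. For each of the twelve horizontal endpoints $z_*$, with target $t_*$, the table gives
$$v(t_*)=v(z_*)+(1,1)+O(\varepsilon).$$

For each such pair choose a point $q_*\in B_\varepsilon$, and give it the average of the two values. Add the segments $[z_*,q_*]$ and $[q_*,t_*]$. Prolong the first beyond $z_*$, and the second beyond $q_*$, until they reach $\partial O$.

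Choose the points $q_*$ one after another, each outside a finite union of planes. Then the new segments avoid the corners of $O$, and they meet earlier segments only at $z_*$ and $t_*$. We may take every $q_*/\varepsilon$ in a fixed small ball, chosen so that the new lines stay at a distance of order $\varepsilon$ from the centres.

Thus, for an absolute $c_1\in(0,\frac14)$, the octahedron $O_j=o_j+c_1\varepsilon O$ meets only its own six arms. Opposite arms have equal slopes. Define $v$ on $O_j$ as the function of the form $v(o_j)+\sum_ks_k|(z-o_j)_k|$ that agrees with the arms.

*Step 2: a piecewise affine map.* Say that $v$ *bends up* at a point, along $e$, if the sum of its one-sided derivatives in the directions $e$ and $-e$ is nonnegative in both components. Say that it does so *strictly* if both sums are positive. Let $\mathcal Q$ be the union of $\partial O$, the segments, and the $O_j$.

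At every point of $\mathcal Q$ other than a centre or a corner of $O$, the map bends up along a segment contained in $\mathcal Q$. At $z_*$ and $q_*$, the forward slope is at least $c/\varepsilon$ and the backward slope is bounded. Every other such point is interior to a segment on which $v$ is affine.

At each corner of $O$, the map bends up strictly along the line of the segment that arrives there. The sum of the two slopes is $(4,4)+O(\varepsilon)$.

Triangulate $O\setminus\bigcup_j\operatorname{int}O_j$ so that the segments and the faces of $O$ and $O_j$ are subcomplexes. Triangulate each $O_j$ by coning from $o_j$. Give the vertices outside $\mathcal Q$ the value $(-200,-200)$, and interpolate affinely. These vertices are minima of both components, so $v$ bends up there too.

Now add to both components $\mu$ times the piecewise affine interpolant of $|z|^2-1$. Redefine $v$ outside $O$ as the $1$-homogeneous extension of its values on $\partial O$. The interpolant bends up strictly at each vertex, along every segment in $O$ through it. So for small $\mu>0$, the new $v$ bends up strictly at every vertex except the centres. At a centre, the component $v_i$ bends up strictly along $e_i$.

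*Step 3: smoothing away from the vertices.* Let $\mathsf d$ be smooth and positive off the vertices. We take it equal to the distance to the vertex near each vertex, equal to $|z-o_j|$ on $\bar B(o_j,c_1\varepsilon/4)$, and equal to $|z|$ for $|z|\ge2$. With a mollifier $\varphi_0$ supported in $B_1$, put
$$\tilde v(z)=\int v(z+h\,\mathsf d(z)\xi)\,\varphi_0(\xi)\,d\xi .$$
This map is smooth off the vertices. Near each vertex it is a constant plus a function $1$-homogeneous about that vertex, and for $|z|\ge2$ it is $1$-homogeneous. In these regions its radial second derivative vanishes. For small $h$, the strict bending at the vertices persists.

We claim that at each point of the remaining compact set there is a unit vector $e$ with $|\partial_e^2\tilde v|\le Ch$, where $C$ is independent of $h$. Near a point $z_0$ that is not a vertex, $v$ is an affine map plus a $1$-homogeneous function of $\Pi(z-z_0)$. Here $\Pi$ is a projection with one-dimensional kernel. By compactness, for small $h$ every averaging ball lies in such a neighbourhood. There,
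$$\tilde v=\text{affine}+\Xi\big(\Pi(z-z_0),h\,\mathsf d(z)\big),$$
with $\Xi$ Lipschitz, $1$-homogeneous, and smooth where its last argument is positive.

The inner map goes between spaces of dimension three. Its differential is either onto or has a kernel. In both cases some unit vector $e$ is sent to a multiple of the position vector, on which $D^2\Xi$ vanishes. Only the term $h\,\partial_3\Xi\,\partial_e^2\mathsf d$ remains in $\partial_e^2\tilde v$, and the claim follows.

Let $\lambda_*>0$ be a lower bound for the Hessian of $\frac14\sqrt{1+|z|^2}$ on $\bar B_2$. Fix $h$ with $Ch<\lambda_*$.

*Step 4: smoothing at the vertices.* Translate a vertex other than a centre to the origin, and let $e$ be its bending direction. After subtracting an affine function, each component becomes a $1$-homogeneous function $w_i$ with $w_i(\pm e)>0$. Writing $z_\perp$ for the part of $z$ orthogonal to $e$, we have
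$$w_i(z)\ge a_1|z\cdot e|-a_2|z_\perp|+a_1|z|$$
for suitable $a_1,a_2>0$. Replace $w_i$ by $w_i\vee_{a_0/4}w_*$, where
$$w_*=a_0+a_1\sqrt{\varsigma^2+(z\cdot e)^2}-a_2\sqrt{\varsigma^2+|z_\perp|^2}.$$
We choose $a_0$ small first, and then $\varsigma$ small.

The result equals $w_i$ for $|z|\ge2a_0/a_1$. It equals $w_*$ on a smaller ball whose radius is independent of $\varsigma$, and there it is strictly convex along $e$. In between, by (2), its radial second derivative is at least $-a_2\varsigma/|z|^2>-\lambda_*$.

At a centre, perform the same operation on each component separately, with $e=e_i$. All these changes can be made arbitrarily small, and confined to arbitrarily small balls. Call the result $\tilde v$ again, and put
$$V=\tilde v+\tfrac14\sqrt{1+|z|^2}\,(1,1).$$
The convexity assertions in (a)–(d) hold, provided the changes at the centres take place in $B(o_j,\rho)$ and $R\rho\le c_1\varepsilon/4$.

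*Step 5: the scales.* Let $\delta_{ji}\in\{1,3,11\}$ be the increase of $v_i$ along the arms $\pm e_i$ at $o_j$. By the table, its decrease along the other horizontal arms is at most $9\delta_{ji}$. The vertical slopes are bounded. With $\vartheta_{ji}=2\delta_{ji}/11$, the map of Step 1 therefore satisfies
$$v_i(o_j+z)-v_i(o_j)\ge\frac{\vartheta_{ji}}\varepsilon\big(Y_i(z)+|z|\big)\qquad\text{on }O_j-o_j.$$

Take the perturbations in Steps 2–4 small enough. Then, for an absolute $C_0$ and some constants $\gamma_{ji}$,
$$-C_0(1+|z|)\le V_i(z)\le Y_i(z)+\tfrac12|z|+C_0\qquad(z\in\mathbb R^3),$$
$$Y_i(z)+\tfrac34|z|-\rho\le\frac{\varepsilon}{\vartheta_{ji}}\big(V_i(o_j+z)-\gamma_{ji}\big)\le C_0|z|+\rho\qquad(|z|\le c_1\varepsilon/4).$$
The terms $\pm\rho$ absorb the changes at the centres. Since $Y_1+Y_2\le-90|z|$, the first line completes (a).

Finally set
$$K_0=7C_0+2,\qquad R=4(K_0+C_0+2),\qquad\rho=\frac{c_1\varepsilon}{4R},$$
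$$(\theta_j)_{ii}=\vartheta_{ji}\rho/\varepsilon,\qquad(k_j)_i=\gamma_{ji}+K_0(\theta_j)_{ii}.$$
The quotient $(V_i^j-V_i)/(\theta_j)_{ii}$ is at least $K_0-7C_0-1>0$ on $\bar B(o_j,3\rho)$. It is at most $K_0+C_0+1-R/4<0$ on $\partial B(o_j,R\rho)$. This is (e).

The diagonal entries of $\theta_j$ are absolute constants not exceeding $\frac12$. They exceed $\rho^{1/4}$ when $\varepsilon$ is small. ∎

## Appendix B. Proof of Lemma 3

Normalize $e=(\sigma,b)$ so that $|e|=1$. Then
$$D^2P(e)[(\sigma',b'),(\sigma',b')]=\langle E_b\sigma',\sigma'\rangle+2\langle E_{b'}\sigma,\sigma'\rangle.$$
On the subspace $\{(\sigma',0):E_b\sigma'=|b|\sigma'\}$, of dimension at least $2^{q-1}$, the Rayleigh quotient is $|b|$. If $\sigma\ne0$, consider also the subspace $\{(sE_{b'}\sigma/|\sigma|,\,b'):b'\perp b\}$, of dimension at least $q-1$. By anticommutation, its Rayleigh quotient is
$$\frac{2s|\sigma|-s^2\beta_0}{1+s^2},\qquad\beta_0=\frac{2P(e)}{|\sigma|^2}\le|b|.$$
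We obtain two bounds.

1. One of the quotients is always at least $1/\sqrt3$. If $|b|\le1/\sqrt3$, take $s=1/\sqrt2$.
2. If $P(e)\le1/50$, one of them is at least $2/3$. If $|b|\le0.7$, take $s=1$.

Now let $Z=(\sigma,b)$ be any unit vector, and put $\nu_i=\langle E_i\sigma,\sigma\rangle$. Then $\nabla P(Z)=(E_b\sigma,\nu/2)$ and $\nu\cdot b=2P(Z)$. Also $|\nu|^2=\langle E_\nu\sigma,\sigma\rangle\le|\nu||\sigma|^2$. Hence
$$|\nabla P|^2\le|\sigma|^2|b|^2+\tfrac14|\sigma|^4\le\tfrac13,$$
$$|\mathbf n_\lambda|^2=|\nabla P|^2-\lambda(6-\lambda)P^2\le\tfrac13-5P^2.$$
The identity $E_bE_\nu E_b=2(\nu\cdot b)E_b-|b|^2E_\nu$ gives
$$P(\nabla P(Z))=\tfrac14\big(2(\nu\cdot b)^2-|b|^2|\nu|^2\big)\le P(Z)^2.$$

If $\Theta e\cdot\mathbf n_\lambda(Z)\le1/\sqrt3-c_0$ for all $Z$ and both values of $\lambda$, the first bound proves the lemma.

Otherwise the reverse inequality holds for some unit $Z$ and some $\lambda$. Then the three quantities
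$$P(Z)^2,\qquad1-|\Theta e|^2,\qquad|\Theta e-\sqrt3\,\mathbf n_\lambda(Z)|^2$$
are $O(c_0)$. Since $|e-\Theta e|^2\le1-|\Theta e|^2$, it follows that $e=\sqrt3\,\nabla P(Z)+O(\sqrt{c_0})$. Therefore $P(e)\le C\sqrt{c_0}$, with $C$ absolute.

For small $c_0$ the second bound applies. It proves the lemma, because $2/3\ge1/\sqrt3+c_0$. ∎

## Appendix C. Proof of Lemma 4

Put $\delta_j=|e^{i2^js/T}-e^{i2^js'/T}|$. Then
$$\delta_{j+1}=\delta_j\sqrt{4-\delta_j^2}\le2\delta_j.$$
Call $j_0\le j<j_0+L$ the window. By (8), $c_{j_0+L}=O(c_j)$ for every $j$ in the window.

*Case 1: $\delta_{j_0}\ge2^{-L}$.* Let $S$ consist of the nonnegative indices in $[j_0+L-p,\,j_0+L)$. This set contains the window, so
$$c_{j_0+L}=O(L^{-1/2})\Big(\sum_Sc_j^2\Big)^{1/2}.$$
By (8), the remaining omitted terms sum to
$$O\big(\kappa^{-1}2^{(j_0+L-p)\kappa}\big)=O\big(\kappa^{-1}2^{L+(L-p)\kappa}c_{j_0}\big).$$
Both contributions are small enough if $L$ is large and then $p$ is large.

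*Case 2: $\delta_{j_0}<2^{-L}$.* The recursion gives $\delta_j\asymp2^{j-j_0}\delta_{j_0}$ for $j_0\le j\le j_0+L$. Hence $c_j\asymp c_{j_0}$ in that range.

Let $j_*$ be the largest index below $j_0$ with $\delta_{j_*}>1$, and put $j_*=-1$ if there is none. For $j_*<j<j_0$ we have $\delta_{j+1}\ge\sqrt3\,\delta_j$, so these terms sum to $O(c_{j_0})$. For $0\le j\le j_*$ we have $c_j=O(2^{(j-j_*)\kappa}c_{j_*})$. So there is $n_0=n_0(\kappa)$ such that the terms with $j\le j_*-n_0$ sum to at most $\frac\kappa2c_{j_*}$.

Let $S$ consist of the nonnegative indices in $(j_*-n_0,\,j_*]$, together with the window indices not congruent modulo $p$ to any of them. If $p>L\ge2n_0$, these indices are pairwise incongruent, and at least $L/2$ window indices are retained. The omitted terms with $j>j_*$ then sum to
$$O(n_0c_{j_0})=O(n_0L^{-1/2})\Big(\sum_Sc_j^2\Big)^{1/2}.$$
For large $L$ this is at most $\frac\kappa2(\sum_Sc_j^2)^{1/2}$. ∎

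## References

1. S. Armstrong, S. Ferguson, T. Kuusi, Higher-order linearization and regularity in nonlinear homogenization, *Arch. Ration. Mech. Anal.* 237 (2020).
2. S. Armstrong, L. Silvestre, C. Smart, Partial regularity of solutions of fully nonlinear, uniformly elliptic equations, *Comm. Pure Appl. Math.* 65 (2012).
3. S. Armstrong, C. Smart, Quantitative stochastic homogenization of elliptic equations in nondivergence form, *Arch. Ration. Mech. Anal.* 214 (2014).
4. P. Assouad, Plongements lipschitziens dans $\mathbb R^n$, *Bull. Soc. Math. France* 111 (1983).
5. L. Caffarelli, P. Souganidis, L. Wang, Homogenization of fully nonlinear, uniformly elliptic and parabolic partial differential equations in stationary ergodic media, *Comm. Pure Appl. Math.* 58 (2005).
6. B. Chu, On singular sets of fully nonlinear uniformly elliptic equations, arXiv:2608.18217.
7. L. C. Evans, Periodic homogenisation of certain fully nonlinear partial differential equations, *Proc. Roy. Soc. Edinburgh Sect. A* 120 (1992).
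8. H. Ishii, P.-L. Lions, Viscosity solutions of fully nonlinear second-order elliptic partial differential equations, *J. Differential Equations* 83 (1990).
9. S. Kim, K.-A. Lee, Higher order convergence rates in theory of homogenization: equations of non-divergence form, *Arch. Ration. Mech. Anal.* 219 (2016).
10. N. Nadirashvili, Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators, *Ann. Scuola Norm. Sup. Pisa* 24 (1997).
11. N. Nadirashvili, V. Tkachev, S. Vlăduţ, A non-classical solution to a Hessian equation from Cartan isoparametric cubic, *Adv. Math.* 231 (2012).
12. N. Nadirashvili, S. Vlăduţ, Nonclassical solutions of fully nonlinear elliptic equations, *Geom. Funct. Anal.* 17 (2007).
13. N. Nadirashvili, S. Vlăduţ, Singular viscosity solutions to fully nonlinear elliptic equations, *J. Math. Pures Appl.* 89 (2008).
14. M. Safonov, Nonuniqueness for second-order elliptic equations with measurable coefficients, *SIAM J. Math. Anal.* 30 (1999).
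15. O. Savin, Small perturbation solutions for elliptic equations, *Comm. Partial Differential Equations* 32 (2007).
16. V. Tkachev, Minimal cubic cones via Clifford algebras, *Complex Anal. Oper. Theory* 4 (2010).
17. J. von Neumann, Probabilistic logics and the synthesis of reliable organisms from unreliable components, in *Automata Studies*, Princeton, 1956.
18. Singular solutions for fully nonlinear elliptic PDE: four dimensions suffice, arXiv:2612.22467.
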